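# Integral homological stability for diffeomorphism groups of iterated connected sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tillmann and Palmer proved homological stability for the *symmetric* diffeomorphism groups of iterated connected sums, whose elements must preserve the decomposition into summands. For the full diffeomorphism groups in high dimensions, stability is known for special summands, such as $S^p\times S^p$.

We prove it, with integral coefficients, for the connected sums $N\sharp\cdots\sharp N$ of every closed simply connected manifold $N$ of dimension at least $5$. The same holds for the mapping class groups.

The main input is algebraic: every family of arithmetic groups of block matrices that contains the block permutations and is closed under stabilisation is homologically stable.

## 1. Introduction

Let $N$ be a closed, connected, oriented smooth $d$-manifold, and let $N_n$ be the connected sum of $n$ copies of $N$ with an open disc removed. Extension by the identity defines a stabilisation map
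$$B\mathrm{Diff}_\partial(N_n)\longrightarrow B\mathrm{Diff}_\partial(N_{n+1}).\tag{1.1}$$
It is a homology isomorphism in a diverging range of degrees when $N$ is a torus, by Harer [Har], and when $N=S^p\times S^p$ with $p\geq3$, by Galatius and Randal-Williams [GRW]. Perlmutter added $S^p\times S^q$ for $p<q<2p-2$, and certain highly connected manifolds with finite middle homology [Per1, Per2].

For a general summand, Tillmann [Til] proved stability for the subgroups of *symmetric* diffeomorphisms, which permute the summands. Palmer [Pal] extended this to parametric connected sums and to manifolds with conical singularities. In this paper we treat all diffeomorphisms of $N_n$, for any simply connected $N$ with $d\geq 5$.

The main difficulty is that a general diffeomorphism mixes the summands. The resulting group of automorphisms of the cohomology is cut out by cup products, cohomology operations, characteristic classes and higher invariants. It need not be a classical group or a wreath product. We therefore prove a stability theorem that needs no description of it.

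### 1.1. Linear systems of groups

**Definition 1.1.** Let $L$ be a finitely generated abelian group. A *linear system* is a choice of subgroup $K(S)\leq\mathrm{Aut}(L^S)$ for each finite set $S$, such that every injection $S\to T$ carries $K(S)$ into $K(T)$ by relabelling and extending by the identity. It is *arithmetic* if the image of each $K(S)$ in $\mathrm{GL}(L^S\otimes\mathbb Q)$ is an arithmetic subgroup of its Zariski closure. We write $K(n)$ for $K(\{1,\dots,n\})$.

**Example 1.2.** If $L$ is finite, every linear system is arithmetic.

**Example 1.3.** Equip $L$ with finitely many multilinear forms and operations, of any degrees. The automorphism groups of the direct sums $L^S$ form an arithmetic system, and so do their congruence subgroups of a fixed level. This includes unitary groups of anisotropic forms over orders in division algebras.

### 1.2. Results

**Theorem A.** *Let $N$ be a closed, simply connected, oriented smooth manifold of dimension $d\geq5$. For every $k$, the map (1.1) induces an isomorphism on $H_k(-;\mathbb Z)$ for all sufficiently large $n$.*

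**Theorem B.** *The same holds for the mapping class groups $\pi_0\mathrm{Diff}_\partial(N_n)$. It also holds for the spaces $B\mathrm{hAut}_*(\bigvee^nZ)$, where $Z$ is any simply connected finite complex.*

An FI-module is a functor from finite sets and injections to abelian groups.

**Theorem C.** *Let $K$ be an arithmetic linear system. Then $S\mapsto H_k(K(S);\mathbb Z)$ is a finitely generated FI-module for every $k$. If each $K(n)$ contains the permutations of the $n$ summands, then $H_k(K(n);\mathbb Z)\to H_k(K(n+1);\mathbb Z)$ is an isomorphism for all sufficiently large $n$.*

All three follow from Theorem D (§3), which says that certain cubes formed from the spaces $BK(S)$ are homologically highly cocartesian. The implications are
$$\text{§§5–8}\ \Longrightarrow\ \text{Theorem D}\ \Longrightarrow\ \text{Theorem C (§3) and Theorems A, B (§4)}.$$

**Remark 1.4.** In the setting of [Pal, Theorem A], let $M$ be a disc of dimension at least $5$, let $P$ be connected, and let $N$ be closed and simply connected. The dimension hypothesis there lets us isotope the copies of $P$ into disjoint balls. The iterated parametric connected sum is then $N'_n$, where $N'=S^d\sharp_PN$ is simply connected. So in this case Theorem A gives stability without the restriction to symmetric diffeomorphisms.

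### 1.3. The hypotheses

**Remark 1.5.** The bound $d\geq5$ is sharp: Konno and Lin [KL] showed that stability fails for $N=S^2\times S^2$. For $N=S^2\times S^3$, stability of $H_1$ was recently obtained by Jin [Jin].

**Remark 1.6.** Our proof uses Noetherian arguments and gives no explicit stable range. We do not compute the stable homology. We also make no claim about $M\sharp N_n$ for an unrelated manifold $M$. There one meets lattices in $O(n,1)$, whose real rank does not grow.

### 1.4. Related work

Special cases of Theorem C are known, usually with explicit ranges. They include general linear groups [vdK], hyperbolic unitary groups [MvdK], further orthogonal and unitary groups [Col, Nad], and congruence subgroups of general linear groups [Put, CEFN]. In particular, Collinet [Col] already used strong approximation to prove stability. For homotopy automorphisms, Lindell and Saleh [LS] proved representation stability for rational homotopy groups. Grey [Gre] proved rational homological stability for homotopy automorphisms and block diffeomorphisms of certain sums of products of spheres.

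Several methods are borrowed. Total complexes of cubes come from FI-homology [CEFN, GL], and were applied to spaces of submanifolds by Guès [Guè]. Section 4 adapts the finiteness arguments of [Kup, BKK]. Deducing connectivity from common neighbours is familiar for clique complexes [Kah]. Proposition 7.5 follows Kneser's method for the congruence subgroup problem [Kne].

**Outline.** In §2 we introduce *tame* diagrams, and in §3 we state Theorem D. Section 4 deduces Theorems A and B from it. Section 5 gives a connectivity criterion for coset complexes, which is checked over finite rings in §6 and over orders in §7. These cases are assembled in §8.

## 2. Tame diagrams

A *diagram* is a functor on the poset of finite subsets of $\{1,2,\dots\}$, and a *module* is a diagram of abelian groups. For a cube $C$ of chain complexes indexed by the subsets of $T$, let $\mathrm{Tot}_TC$ be its iterated mapping cone. In it, $C(S)$ is shifted up by $|T\smallsetminus S|$.

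**Definition 2.1.** A module $M$ is a *tame module* if, for each $k$, the homology of $\mathrm{Tot}_TM$ vanishes in degrees $\leq k$ once $|T|$ is large. A diagram $Y$ of spaces is *tame* if, for each $k$ and all large $|T|$, the homology of $\mathrm{Tot}_TC_*(Y(-);\mathcal L)$ vanishes in degrees $\leq k$ for every local system $\mathcal L$ on $Y(T)$. A diagram $G$ of groups is *tame* if $BG$ is.

These conditions depend only on the values on large sets. Constant modules are tame. If two terms of a short exact sequence of modules are tame, so is the third.

**Remark 2.2.** Suppose the vanishing for $Y$ holds whenever $|T|\geq n_0$. Then it holds with the same bound for the shifted cubes $S\mapsto Y(B\cup S)$, where $B\cap T=\varnothing$ and $\mathcal L$ lives on $Y(B\cup T)$. Indeed, if $C(B;T)$ denotes the total complex, then $C(B;T\cup b)$ is the cone of $C(B;T)\to C(B\cup b;T)$, and we may induct on $|B|$.

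**Lemma 2.3.** *Let $F\to E\to Y$ be a fibre sequence of diagrams of pointed connected spaces. If $F$ and $Y$ are tame, so is $E$.*

*Proof.* For $S\subseteq S'$, let $E(S,S')$ be the homotopy pullback of $E(S')$ to $Y(S)$. In each coordinate, the cube $E(S)=E(S,S)$ factors by first enlarging $S'$ and then enlarging $S$. Its total complex is therefore an iterated extension of those of the cubes
$$(A',B')\longmapsto E(B',B\cup A'),\qquad A'\subseteq A,\quad B'\subseteq B,$$
one for each partition $T=A\sqcup B$. One of $A$ and $B$ is large.

If $B$ is large, fix $A'$. The cube in $B'$ is pulled back from a single fibration over $Y(B)$. The Serre spectral sequence and tameness of $Y$ give the required vanishing.

If $A$ is large, fix $B'$. The cube in $A'$ fibres over $Y(B')$ with fibre $A'\mapsto F(B\cup A')$. The Serre spectral sequence and Remark 2.2 give the vanishing. ∎

**Lemma 2.4.** *If $M$ is a tame module, the diagram of Eilenberg–MacLane spaces $B^jM$ is tame for every $j\geq1$. Hence a diagram $Y$ of pointed connected spaces is tame if $\pi_1Y$ is a tame diagram of groups and $\pi_jY$ is a tame module for all $j\geq2$.*

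*Proof.* The free module on a generator at $S_0$ has value $\mathbb Z$ on supersets of $S_0$ and $0$ elsewhere. Its total complex is acyclic unless $T=S_0$.

First let $M$ be free on generators at sets of size at most $m$. Then $B^jM(S)$ is a weak product of copies of $B^j\mathbb Z$, to which we give a cell structure with one vertex. An $i$-cell involves at most $i$ factors. So it occurs exactly for the supersets of one set of size at most $mi$. The total complex, with any local coefficients, is thus acyclic in degrees below $|T|/m$.

A general tame module is generated on sets of bounded size, because $H_0\mathrm{Tot}_TM=0$ for large $T$. It is therefore a quotient of a free module as above, and the kernel is again tame. Iterating and applying the Dold–Kan correspondence gives a simplicial resolution $M_\bullet$ by such free modules. The spectral sequence of $B^jM\simeq|B^jM_\bullet|$ proves the first claim. The second follows by applying Lemma 2.3 to the Postnikov tower. ∎

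Let OI be the category of finite ordered sets and order-preserving injections. A functor on OI restricts to a diagram. Finitely generated OI-modules are closed under submodules [SS, §7], and also under quotients, extensions and tensor products.

Call an OI-group *small* if it has a finite subnormal series whose quotients are finitely generated OI-modules. Smallness passes to subgroups, quotients and extensions.

**Lemma 2.5.** *Finitely generated OI-modules are tame modules, and small OI-groups are tame.*

*Proof.* A finitely generated OI-module has a resolution by finite sums of representables. These restrict to free modules generated on sets of bounded size. The second claim follows from Lemmas 2.3 and 2.4. ∎

**Lemma 2.6.** *Let $Y$ be a tame diagram of spaces.*

(a) *Suppose that each $H_kY$ extends to an FI-module whose values are finitely generated groups. Then these FI-modules are finitely generated.*

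(b) *Suppose that there are identifications $H_kY(S)=h_k(|S|)$ under which all inclusions of an $(n-1)$-set in an $n$-set induce the same map $s\colon h_k(n-1)\to h_k(n)$. Then $s$ is an isomorphism for large $n$.*

*Proof.* We induct on $k$. In either case $H_jY$ is a tame module for $j<k$. The spectral sequence
$$E^2_{ij}=H_i\mathrm{Tot}_T(H_jY)\ \Longrightarrow\ H_{i+j}\mathrm{Tot}_TC_*(Y)$$
then gives $E^2_{0k}=E^2_{1k}=0$ for large $T$. The first vanishing proves (a), and surjectivity in (b).

The second says that $\bigoplus_{i<j}h_k(n-2)\to\bigoplus_ih_k(n-1)\to h_k(n)$ is exact. Every element in the image of the first map has coordinate sum zero. If $s(x)=0$, then $(x,0,\dots,0)$ lies in that image, so $x=0$. ∎

## 3. Homological stability for linear systems

Let $R$ be a ring with involution $a\mapsto\bar a$, whose additive group is finitely generated. Give the right module $R^S$ the form $\langle x,y\rangle=\sum\bar x_iy_i$, and let $U(S)$ be its unitary group. A *system over $R$* is a family of subgroups $K(S)\leq U(S)$ compatible with injections. It is *arithmetic* if each image in $\mathrm{GL}(R^S\otimes\mathbb Q)$ is arithmetic in its Zariski closure.

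A linear system is a system over $\mathrm{End}(L)\times\mathrm{End}(L)^{\mathrm{op}}$ with the exchange involution, because for this ring $U(S)=\mathrm{Aut}(L^S)$.

**Theorem D.** *Every arithmetic system over $R$ is tame.*

*Proof of Theorem C, assuming Theorem D.* Each $K(S)$ is an extension of an arithmetic group by a finite group, so its homology groups are finitely generated [BS]. Apply Lemma 2.6(a). If $K(n)$ contains the permutations, all the structure maps $K(n-1)\to K(n)$ are conjugate, and Lemma 2.6(b) applies. ∎

## 4. Proof of stability for diffeomorphism groups

### 4.1. Families of manifolds

**Construction 4.1.** Let $A_0$ and $A$ be compact, simply connected, oriented $d$-manifolds with non-empty boundary. Fix a boundary chart $\mathbb R^{d-1}_+\times\mathbb R\subset A_0$ and a disc $D^{d-2}\times[0,1]\subset\partial A$. Form $A_S$ by gluing to $A_0$ one copy of $A$ along $D^{d-2}\times[2i,2i+1]\subset\partial A_0$ for each $i\in S$.

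An order-preserving injection $S\to T$ is realised by an embedding $A_S\to A_T$ that identifies corresponding copies of $A$. On $A_0$ we require it to be compactly supported in the chart and to change only the last coordinate. These embeddings form a convex set. The homotopy groups considered below are therefore functors on OI.

**Lemma 4.2.** *For simply connected finite complexes $Z_0$ and $Z$, the OI-module $S\mapsto\pi_j(Z_0\vee\bigvee_SZ)$ is finitely generated. So is $S\mapsto\pi_j\mathrm{Emb}(\{1,\dots,r\},A_S)$ for each $r$.*

*Proof.* The collapse maps split the first group as a direct sum of cross-effects indexed by the subsets $Q\subseteq S$. The cross-effect at $Q$ is $\pi_j$ of the total homotopy fibre of the $Q$-cube of collapse maps. This cube is strongly cocartesian with $2$-connected edges, so it is $(|Q|+1)$-cartesian [Goo, Theorem 2.3]. The cross-effect thus vanishes for $|Q|\geq j$. The others are finitely generated groups by Serre's theorem.

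The second claim follows from the Fadell–Neuwirth fibrations. Their fibres are punctured copies of $A_S$, which are wedges of the above form. ∎

### 4.2. Higher homotopy groups

Let $V_0\subset A_0$ and $V\subset A$ be compact codimension-zero submanifolds, disjoint from the chart and the gluing disc. Assume that each is built from a collar on its intersection $\partial_0$ with the ambient boundary by attaching handles of index at most $d-3$. Let $C_0$ and $C$ be the closures of their complements. Then $A_S$ contains the disjoint union $V_S=V_0\sqcup(S\times V)$, with complement $C_S$.

**Proposition 4.3.** *For $j\geq1$, the module $S\mapsto\pi_j\mathrm{Diff}_\partial(A_S)$ is tame if and only if $S\mapsto\pi_j\mathrm{Diff}_\partial(C_S)$ is.*

*Proof.* Isotopy extension gives fibre sequences
$$\mathrm{Diff}_\partial(C_S)\to\mathrm{Diff}_\partial(A_S)\to\mathrm{Emb}_{\partial_0}(V_S,A_S).$$
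We show that the homotopy groups of the last term, in positive degrees and based at the inclusion, are small. The map between our two modules then has finitely generated kernel and cokernel, and Lemma 2.5 applies.

We use the following facts about the embedding calculus tower $T_r$ [Wei, GW, GK]; see also [Kup, §3].

- Because the handles have index at most $d-3$, the connectivity of $\mathrm{Emb}_{\partial_0}\to T_r$ tends to infinity with $r$, uniformly in $S$.
- The space $T_1$ consists of sections, relative to $\partial_0$, of a bundle over $V_S$ whose fibre is the frame bundle of $A_S$.
- For $r\geq2$, the fibre of $T_r\to T_{r-1}$ is a space of sections over the unordered configurations of $r$ points in $V_S$, relative to the diagonals and to $\partial_0$. The fibre at a configuration $c$ is the total homotopy fibre of $c'\mapsto\mathrm{Emb}(c',A_S)$, for $c'\subseteq c$. The base may be replaced by a finite CW pair.

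Each of these section spaces is a product over the subsets $Q\subseteq S$ with $|Q|\leq r$, where $Q$ records which copies of $V$ a configuration meets. The structure map for $S\subseteq T$ comes from the natural transformation $\mathrm{Emb}_{\partial_0}(O\cap V_S,A_S)\to\mathrm{Emb}_{\partial_0}(O,A_T)$ on open sets $O\subseteq V_T$. It is therefore null into the factors with $Q\not\subseteq S$, and is induced by $A_S\subset A_T$ on the others.

Choose one finite CW pair for each value of $|Q|$ and filter by skeleta. The homotopy groups of the section spaces are then finite iterated extensions of subquotients of OI-modules
$$S\longmapsto\mathbb Z\{Q\subseteq S:|Q|=\rho\}\otimes M(S).$$
Here $M(S)$ is a homotopy group of $SO(d)$ or of an ordered configuration space of $A_S$. These spaces are simple, so basepoints cause no ambiguity. By Lemma 4.2 all these modules are finitely generated. Induction up the tower completes the proof. ∎

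From now on $A_0=A=N_1$, so that $A_S\cong N_{|S|+1}$.

**Proposition 4.4.** *The module $S\mapsto\pi_j\mathrm{Diff}_\partial(A_S)$ is tame for all $j\geq1$.*

*Proof.* Since $d\geq5$, the manifold $N$ has a handle decomposition with one $0$-handle, one $d$-handle and no handles of index $1$ or $d-1$. Remove the $0$-handle to obtain $N_1$. Let $C$ be the union of the handles of index $d-2$ and $d$, together with a tube joining them to the gluing region. The rest of $N_1$ is a submanifold $V$ as above. Make the same choice in $A_0$. By Proposition 4.3 it suffices to treat $C_S$. Here $C_0\cong C$ is a disc with some number $\beta$ of $2$-handles.

Apply Proposition 4.3 again, now with base $C_0$, with $V_0$ empty, and with the piece $D^d$ containing $\beta$ standard copies of $D^{d-3}\times D^3$. Gluing on discs does not change the homotopy groups of $\mathrm{Diff}_\partial$. So $\pi_j\mathrm{Diff}_\partial(C'_S)$ is a tame module, where $C'_S$ is obtained from $C_0$ by gluing on copies of $C'=\natural^\beta(S^2\times D^{d-2})$.

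If $C$ is spin, then $C\cong C'$ and we are done. Otherwise $\partial C_0$ is simply connected, non-spin and of dimension at least $4$. In such a manifold, any two links with the same number of components and orientation-compatible framings are isotopic. Indeed, the links are isotopic by general position, and the framing of a component is changed by sweeping it over a sphere on which $w_2\neq0$.

Apply this to the attaching circles of the $2$-handles indexed by a finite set $T$. It shows that the cubes $\pi_j\mathrm{Diff}_\partial(C_S)$ and $\pi_j\mathrm{Diff}_\partial(C'_S)$, for $S\subseteq T$, are isomorphic. Tameness depends only on these cubes. ∎

### 4.3. Mapping class groups

Let $Z$ be a simply connected finite complex and put $Z_S=\bigvee_{\{0\}\cup S}Z$. Put $\Pi=\bigoplus_{j\geq0}H_j(Z;\mathbb Z)$ and $L=\tilde H^*(Z;\Pi)$. A self-equivalence $f$ of $Z_S$ acts on $L^{\{0\}\cup S}$ by $(f^*)^{-1}$.

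**Lemma 4.5.** *The kernel $\mathcal I(S)$ of this action of $\pi_0\mathrm{hAut}_*(Z_S)$ is a small OI-group.*

*Proof.* The chain complex of $Z_S$ is equivalent to the sum of its homology groups, each of which is a summand of a power of $\Pi$. So an element of $\mathcal I$ induces a chain map homotopic to the identity. In particular it acts trivially on cohomology with any coefficients.

Let $p_j$ be the $j$th Postnikov truncation map of $Z_S$, and let $\mathcal I^j=\{f\in\mathcal I:p_jf\simeq p_j\}$. Then $\mathcal I^1=\mathcal I$, and $\mathcal I^j$ is trivial for $j\geq\dim Z$. For $f\in\mathcal I^{j-1}$, obstruction theory gives $[p_jf]=[p_j]\cdot\delta_f$, where $\delta_f\in H^j(Z_S;\pi_jZ_S)$ is well defined modulo the stabiliser of $[p_j]$. We have
$$\delta_{fg}=\delta_g+g^*\delta_f=\delta_g+\delta_f.$$
Thus $\mathcal I^{j-1}/\mathcal I^j$ is a subquotient of $H^j(Z_S;\pi_jZ_S)$. This is natural in $S$, using collapse maps in the first variable and inclusions in the second. That OI-module is finitely generated by Lemma 4.2. ∎

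**Proposition 4.6.** *The diagram of groups $S\mapsto\pi_0\mathrm{Diff}_\partial(A_S)$ is tame.*

*Proof.* Take $Z=N_1$, so that $A_S\simeq Z_S$, and consider
$$\pi_0\mathrm{Diff}_\partial(A_S)\to\pi_0\mathrm{hAut}_\partial(A_S)\to\pi_0\mathrm{hAut}_*(A_S)\to\mathrm{Aut}(L^{\{0\}\cup S}).$$
We first show that all three kernels are small.

By Cerf's theorem [Cer], the first kernel is a quotient of the structure group $\mathcal S_\partial(A_S\times[0,1])$. Surgery theory [Wal] gives an exact sequence of groups
$$L_{d+2}(\mathbb Z)\to\mathcal S_\partial(A_S\times[0,1])\to[\Sigma(A_S/\partial A_S),G/O],$$
natural for codimension-zero embeddings. The first term is constant and finitely generated. By the Atiyah–Hirzebruch spectral sequence and Poincaré duality, the last is built from subquotients of the finitely generated OI-modules $H_{d+1-j}(A_S;\pi_j(G/O))$.

The second kernel is a quotient of $\pi_1\mathrm{Map}_*(S^{d-1},A_S)\cong\pi_dA_S$. A class $\alpha$ maps to the composite $A_S\to A_S\vee S^d\to A_S$ of a pinch map with $\mathrm{id}\vee\alpha$, which is natural in $S$. So this kernel is small by Lemma 4.2. The third is small by Lemma 4.5.

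The summands of $N_n$ can be permuted by diffeomorphisms, so the images of the groups $\pi_0\mathrm{Diff}_\partial(N_n)$ in $\mathrm{Aut}(L^n)$ form a linear system $K$. We recall Sullivan's argument that it is arithmetic.

For a simply connected finite complex, the group of self-equivalences has arithmetic image in the automorphisms of rational cohomology [Sul, Theorem 10.3]. For the closed manifold $N^{\sharp n}$, the same then holds for the subgroup $\mathcal E$ fixing the orientation and the rational Pontryagin classes. The cosets in $\mathcal E$ of the image of $\pi_0\mathrm{Diff}^+(N^{\sharp n})$ inject into the set of manifold structures with prescribed rational Pontryagin classes. This set is finite by the surgery exact sequence. Finally, $\pi_0\mathrm{Diff}_\partial(N_n)\to\pi_0\mathrm{Diff}^+(N^{\sharp n})$ is onto.

Theorem D and Remark 2.2 now show that $S\mapsto K(\{0\}\cup S)$ is tame. Lemmas 2.3 and 2.5 finish the proof. ∎

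### 4.4. Stability

*Proof of Theorems A and B, assuming Theorem D.* By Propositions 4.4 and 4.6 and Lemma 2.4, the diagram $B\mathrm{Diff}_\partial(A_S)$ is tame.

View $A_T$ as a ball in which some small discs have been replaced by copies of $N_1$. After being pushed into the interior, the embeddings $A_S\to A_T$ for different injections differ by elements of $\mathrm{Diff}_\partial(A_T)$, by the disc theorem. They therefore induce the same map on the homology of classifying spaces. Lemma 2.6(b) gives Theorem A. Applied to Proposition 4.6, it gives the statement about mapping class groups.

The diagram $\pi_0\mathrm{hAut}_*(Z_S)$ is tame by Lemma 4.5, Sullivan's theorem and Theorem D. The higher homotopy groups of $\mathrm{hAut}_*(Z_S)$ are those of $\prod_{\{0\}\cup S}\mathrm{Map}_*(Z,Z_S)$, based at the inclusions. Filtering $Z$ by skeleta and using Lemma 4.2 shows that they are finitely generated OI-modules. Lemmas 2.4 and 2.6(b) apply again. ∎

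## 5. Coset complexes

In §§5–7, $K$ is a system over $R$ which is *saturated*, meaning that $K(T)\cap U(S)=K(S)$ for $S\subseteq T$. Write $K_\infty=\bigcup K(n)$. An index is *new* if it is not involved in any object chosen so far.

### 5.1. Vertices

A *vertex* is a pair $(ge_i,i)$ with $g\in K_\infty$. We call $i$ its *colour*, and use the same letter for a vertex and its vector. The vector $e_i$ always has colour $i$. Two vertices are *adjacent* if they are orthogonal and have different colours. A *clique* is a finite set of pairwise adjacent vertices.

The group $K_\infty\rtimes\Sigma_\infty$ acts on vertices, with permutations acting on both coordinates and colours. Let $\mathcal V_n$ be the set of vertices lying in $R^n$ with colour at most $n$, and put $\tilde K_n=K(n)\rtimes\Sigma_n$.

**Lemma 5.1.** (a) (Swaps.) *For adjacent $v,w\in\mathcal V_n$ there is an element $t_{v,w}\in\tilde K_n$ that transposes their colours and acts on vectors by*
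$$x\longmapsto x-(v-w)\langle v-w,x\rangle.$$
*It exchanges $v$ and $w$ and fixes their common neighbours.*

(b) (Substitution.) *Let $v$ and $w$ be vertices, where $w$ has colour $i$ and the two supports meet at most in $i$. Then $v-e_iv_i+wv_i$ is a vertex of the same colour as $v$.*

*Proof.* (a) Write $v=ge_i$ and let $l$ be new. Put $t_{v,e_l}=g(i\;l)g^{-1}$, and define $t_{w,e_l}$ similarly. Then $t_{v,e_l}t_{w,e_l}t_{v,e_l}$ acts as stated, and it lies in $\tilde K_n$ by saturation.

(b) Write $w=ge_i$. After conjugating $g$ by a permutation fixing $i$ and the support of $w$, we may assume that $g$ fixes $e_j$ for all other $j$ in the support of $v$. The required vertex is $gv$. ∎

By (b), the entries of vertices are closed under products. They are also closed under the involution, because $g^{-1}=g^*$. So their additive span is a subring with involution. We call $K$ *reduced* if this subring is $R$. We call $K$ *bounded* if the supports of its vertices have bounded size.

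### 5.2. A connectivity criterion

Let $X_n$ be the simplicial complex whose simplices are the sets $\{(ge_i,i):i\in T\}$, with $g\in K(n)$ and $T\subseteq\{1,\dots,n\}$. Those with colour set $T$ correspond to the cosets of $K(\{1,\dots,n\}\smallsetminus T)$. Shapiro's lemma therefore identifies the total complex of Definition 2.1 with
$$C_*\bigl(K(n);\tilde C_*(X_n)[1]\otimes\mathcal L\bigr).$$
Call a complex *$k$-acyclic* if its reduced homology vanishes in degrees $\leq k$. Then $K$ is tame if and only if, for each $k$, the complex $X_n$ is $k$-acyclic for large $n$. (For "only if", take $\mathcal L=\mathbb Z[K(n)]$.) Also, if $X_n$ is connected and $n\geq 2$, then $K(n)$ is generated by the groups $K(S)$ with $|S|=n-1$.

Put $\mathbf 1=e_1+\dots+e_n$, and call the vectors $g\mathbf 1$ with $g\in K(n)$ *marks*. If $K(n)$ fixes $\mathbf 1$, then vertices whose span contains $\mathbf 1$ have no common neighbour in $X_n$. So we ask for common neighbours only in general position.

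**Definition 5.2.** An *$r$-genericity relation* on $\mathcal V_n$ is a relation "$\tau$ is generic over $B$", between finite sets $\tau\subseteq\mathcal V_n$ and finite sets $B$ of vertices in $\mathcal V_n$ and marks, with the following properties.

- **(G1)** It is $\tilde K_n$-invariant, holds for $\tau=\varnothing$, and passes to subsets of $\tau$ and of $B$.
- **(G2)** If $\sigma$ is generic over $B$ and $\tau$ is generic over $B\cup\sigma$, then $\sigma\cup\tau$ is generic over $B$. The converse holds if $\sigma\cap\tau=\varnothing$.
- **(G3)** Any set of at most $r$ of the $e_i$ is generic over $\mathbf 1$.
- **(G4)** Suppose that $x$ is generic over $\mathbf 1$, that $x\cup\mathbf 1\subseteq B$, and that $|B|\leq r$. Then some vertex of $\mathcal V_n$ adjacent to all of $x$ is generic over $B$.

**Proposition 5.3.** *For each $k\geq0$ there is an $r$, depending only on $k$, with the following property. If $n>r$ and $\mathcal V_n$ has an $r$-genericity relation, then $X_n$ is $k$-acyclic.*

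*Proof.* We use the following consequence of the Leray spectral sequence. Let $Z$ be a subcomplex of a product $P\times P'$ of regular cell complexes. If all fibres of $Z\to P$ are $(j-1)$-acyclic, then $Z\to P$ is surjective on homology in degrees $\leq j$.

Call $(x,B)$ *admissible* if $x\subseteq B$ and $x$ is generic over some mark in $B$. Let $G(x;B)$ be the complex of cliques in $\mathcal V_n$ that are adjacent to all of $x$ and generic over $B$.

**Step 1.** *Put $\rho(-1)=0$ and $\rho(j)=\rho(j-1)+j+2$. If $(x,B)$ is admissible and $|B|+\rho(j)\leq r$, then $G=G(x;B)$ is $j$-acyclic.*

For $j=-1$ this follows from (G4) and invariance. For $j\geq0$, choose a vertex $v$ of $G$ and form
$$Z=\bigcup_{\sigma\in G^{(j)}}\sigma\times G(x\cup v;\,B\cup v\cup\sigma),$$
$$Z'=\bigcup_{\sigma\times\alpha\in Z^{(j)}}\sigma\times\alpha\times G(x\cup\sigma\cup\alpha;\,B\cup\sigma\cup\alpha),$$
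where superscripts denote skeleta. By (G1) and (G2) these are subcomplexes of products, and all the pairs that occur are admissible. In each pair $B$ has grown by at most $j+2$. By induction, the fibres of $Z\to G^{(j)}$ and of $Z'\to Z^{(j)}$ are $(j-1)$-acyclic. So the first of the three projections $p_1,p_2,p_3\colon Z'\to G$ is surjective on homology in degrees $\leq j$.

For a cell $\sigma\times\alpha\times\tau$ of $Z'$, each of $\sigma\cup\tau$, $\alpha\cup\tau$ and $\alpha\cup v$ is a simplex of $G$, by (G2). Straight lines thus give homotopies $p_1\simeq p_3\simeq p_2\simeq v$. Hence $G$ is $j$-acyclic.

The sets $B$ in the next two steps have size bounded in terms of $k$. We choose $r$ so large that Step 1 applies to all of them.

**Step 2.** *A clique of at most $2k+2$ vertices that is generic over a mark $\mu$ is a simplex of $X_n$.*

Write the clique as $\sigma\sqcup w$. By induction on its size and by invariance, we may assume that $\sigma$ consists of basis vectors. By (G2) and (G3), the complex $G(\sigma;\sigma\cup\mu)$ contains $w$, and $G(\sigma;\sigma\cup\mathbf 1)$ contains some $e_i$. Both are connected, and both contain the non-empty complex $G(\sigma;\sigma\cup\mu\cup\mathbf 1)$. So there is an edge path from $w$ to $e_i$ through neighbours of $\sigma$. The swaps along this path fix $\sigma$ and take $w$ to $e_i$.

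**Step 3.** For each simplex $\sigma$ of $X_n^{(k)}$, use (G3) and invariance to choose a mark $\mu_\sigma$ over which it is generic. Put
$$B_\sigma=\sigma\cup\mathbf 1\cup\{\mu_{\sigma'}:\varnothing\neq\sigma'\subseteq\sigma\},\qquad Z=\bigcup_\sigma\sigma\times G(\sigma;B_\sigma)^{(k)}.$$
By Step 1, the projection $p_1\colon Z\to X_n$ is surjective on homology in degrees $\leq k$. For a cell $\sigma\times\tau$, the clique $\sigma\cup\tau$ is generic over $\mu_\sigma$, so it lies in $X_n$ by Step 2. Hence $p_1\simeq p_2$. But $p_2$ factors through $G(\varnothing;\mathbf 1)^{(k+1)}$, which is a $k$-acyclic subcomplex of $X_n$ by Steps 1 and 2. ∎

**Corollary 5.4.** *If $K$ is bounded, it is tame.*

*Proof.* Declare everything to be generic. For large $n$, a basis vector outside the supports and colours of $x$ satisfies (G4). ∎

For the remaining cases we use the following relation. Given a ring $R'\supseteq R$ with involution, call $\tau$ *$R'$-independent of $B$* if each $w\in\tau$ has a *dual* $y_w\in(R')^n$. This means that $\langle w,y_w\rangle=1$ and that $y_w$ is orthogonal to $B\cup(\tau\smallsetminus w)$.

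This relation satisfies (G1)–(G3) when $n>r$. For (G2), replace the dual $y_v$ of $v\in\sigma$ by $y_v-\sum_{w\in\tau}y_w\langle w,y_v\rangle$. For (G3), use $e_i-e_l$ with $l$ an unused index.

## 6. Finite rings

A non-zero ring with involution is *$*$-simple* if it has no proper non-zero two-sided ideal stable under the involution.

**Proposition 6.1.** *If $R$ is finite and $*$-simple and $K$ is reduced, then $K$ is tame.*

By Corollary 5.4 we may assume that $K$ is unbounded. The ring $R$ has prime characteristic $p$. A *block* is a vector $z=\sum_{i\in P}e_i-\sum_{i\in P'}e_i$, where $P$ and $P'$ are disjoint sets of size $p$. Note that $\langle z,z\rangle=0$.

**Lemma 6.2.** *Let $z_1,\dots,z_t$ be blocks with disjoint supports not containing $j$. Then $e_j+\sum z_ia_i$ is a vertex of colour $j$ for all $a_i\in R$.*

*Proof.* By repeated substitution at $j$, it suffices to treat one block. Let $I$ be the set of $a\in R$ that occur with arbitrarily large multiplicity as an entry of a vertex. Since $R$ is finite and $K$ is unbounded, $I\neq0$. We claim that
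$$a\in I\iff e_j+za\text{ is a vertex of colour }j.\tag{6.1}$$
By symmetry, the right side does not depend on $j$ or $z$. Repeated substitution gives "$\Leftarrow$".

Conversely, let the vertex $v$ have entry $a$ on a set $P$ of size $p$ not containing its colour. Exchanging $P$ with a new set $P'$ gives a vertex $v'=v-za$ of the same colour, and $\langle v',z\rangle=-p\bar a=0$. For new $j$ we obtain $t_{v',e_j}(v)=e_j+za$. This proves (6.1).

The identity $t_{e_j+za,\,e_l}(e_l+zb)=e_j+z(a+b)$ shows that $I$ is an additive subgroup. Substitution shows that $I$ is closed under left and right multiplication by entries of vertices. Since $K$ is reduced, $I$ is an ideal.

Finally, let $a\in I$ and let $v$ be a vertex with $\langle z,v\rangle=1$, such as a suitable basis vector. For new $j$ and $l$,
$$t_{e_j+za,\,e_l}(v)=v-(e_j+za-e_l)\bar a.$$
This vertex still pairs to $1$ with $z$, and it has acquired the entry $\bar a$ at $l$. Repeating shows that $\bar a\in I$. By $*$-simplicity, $I=R$. ∎

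*Proof of Proposition 6.1.* We verify (G4) for $R$-independence when $n$ is large.

Using duals of $x$ orthogonal to $\mathbf 1$, put $y'=e_1-\sum_{v\in x}y_v\langle v,e_1\rangle$. Then $y'\perp x$ and $\langle\mathbf 1,y'\rangle=1$. By the pigeonhole principle there are three coordinates $i_1,i_2,i_3$ on which every vector of $B\cup y'$ is constant. Put $u=e_{i_1}-e_{i_2}$ and $y=y'+e_{i_1}-e_{i_3}$. Then
$$u\perp B,\qquad y\perp x,\qquad\langle u,y\rangle=\langle\mathbf 1,y\rangle=1.$$
It remains to find a vertex, of a colour not used by $x$, that pairs with $x\cup u$ exactly as $y$ does.

Define the *pattern* of a coordinate $i$ to be $\pi_i=(\langle b,e_i\rangle)_{b\in x\cup u}$. The number of patterns is bounded independently of $n$. Choose a set $J$ containing one coordinate of each pattern that occurs. For $i\in J$, let $a_i$ be the sum of the entries of $y$ at the coordinates of pattern $\pi_i$. Then $\sum a_i=1$.

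Choose $j\notin J$ of the most frequent pattern, and not a colour of $x$. For $i\in J$, choose a block $z_i$ with entry $1$ at $i$ whose other coordinates have pattern $\pi_j$. For large $n$, these blocks can be taken disjoint from each other and from $j$. By Lemma 6.2, $w=e_j+\sum z_ia_i$ is a vertex. Its pairings with $x\cup u$ are
$$\pi_j+\sum_{i\in J}(\pi_i-\pi_j)a_i=\sum_{i\in J}\pi_ia_i,$$
which are those of $y$. Proposition 5.3 now applies. ∎

## 7. Orders in semisimple algebras

In this section $R$ is an order in a $*$-simple $\mathbb Q$-algebra $D$. Let $F$ be the number field of central elements fixed by the involution. Write $R_p=R\otimes\mathbb Z_p$ and $D_p=D\otimes\mathbb Q_p$. For an archimedean place $\nu$ of $F$, write $D_\nu=D\otimes_FF_\nu$.

### 7.1. Classical groups

Call an archimedean place $\nu$ *definite* if $D_\nu$ has a faithful representation on a Euclidean space in which the involution is the adjoint. Then $D_\nu$ and $D_\nu^n$ carry operator norms.

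At an indefinite place, every hermitian element is a sum of at most $\dim D$ elements $\bar aa$. To see this, suppose that the convex cone of all such sums is proper. Then some non-zero functional $\phi$, vanishing on skew elements, is non-negative on it. The semidefinite form $\phi(\bar ab)$ yields a Euclidean representation, which is faithful by $*$-simplicity. The bound on the number of terms is Carathéodory's theorem.

A tuple of vectors is *unimodular* over a ring if it has a dual tuple over that ring. The unitary group of $D^n$ is an $F$-form of a general linear, symplectic or orthogonal group. Let $\mathbf G$ be the corresponding simply connected group, a form of $\mathrm{SL}$, $\mathrm{Sp}$ or $\mathrm{Spin}$. Let $\mathbf G_b$ be the pointwise stabiliser of a tuple $b$. We need the following standard facts.

**Theorem 7.1.** *Assume that there is an indefinite place. Let $b$ be unimodular over $D$. Let $Q$ be the $F$-variety of tuples $w$ such that $(b,w)$ is unimodular with a prescribed Gram matrix. Suppose that $n$ is large in terms of $\dim D$ and the lengths of $b$ and $w$.*

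(a) *$\mathbf G_b(F)$ is dense in the adelic points of $\mathbf G_b$ away from the indefinite places.*

(b) *$\mathbf G_b$ acts transitively on the points of $Q$ over $F$, over each completion, and over the local integers at almost all finite places.*

(c) *If $Q$ has an adelic point, then $Q(F)$ is non-empty and dense in the adelic points away from the indefinite places.*

*Proof.* By Witt's theorem, $Q$ is homogeneous under $\mathbf G_b$. Both $\mathbf G_b$ and the stabilisers $\mathbf G_{b,w}$ are extensions of a simply connected classical group by a unipotent group. The classical group is that of the orthogonal complement modulo its radical. For large $n$ it is almost simple, and non-compact at the indefinite places. So (a) is strong approximation [PR, Theorem 7.12].

At finite places, (b) follows from the vanishing of $H^1$ for simply connected groups, Lang's theorem and Hensel's lemma [PR, Theorems 6.1 and 6.4]. At an archimedean place, the stabiliser of $b$ in the full unitary group is transitive by Witt's theorem. For large $n$, the stabiliser of $(b,w)$ meets all its components. So $Q(F_\nu)$ is connected, and the orbits of $\mathbf G_b(F_\nu)$, being open, coincide. Transitivity over $F$ then follows from the Hasse principle for $\mathbf G_{b,w}$ [PR, Theorem 6.6].

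Homogeneous spaces of such groups, with connected stabilisers having no non-trivial characters, satisfy the Hasse principle [Bor, §7]. Together with (a) and (b), this gives (c). ∎

For the module $D^m$, put $\mathbf H=\mathbf G_{\mathbf 1}$. This group is semisimple, because $\langle\mathbf 1,\mathbf 1\rangle=m$ is invertible. Let $\Delta\leq\mathbf H(F)$ be the stabiliser of $R^m$, and let $\Delta_p\leq\mathbf H(F\otimes\mathbb Q_p)$ be the stabiliser of $R_p^m$.

### 7.2. A dichotomy

**Lemma 7.2.** *Let $K$ be arithmetic, reduced and unbounded. Then there is an indefinite place, and for every large $m$ some finite-index subgroup of $\Delta$ acts through $K(m)$.*

*Proof.* Let $\mathfrak g$ be the union of the rational Lie algebras of the Zariski closures of the $K(n)$. It consists of skew-hermitian matrices over $D$, and is normalised by $K_\infty$ and by permutations. We write $xay^*$ for the matrix $(x_ia\bar y_j)$.

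*Case 1: $\mathfrak g=0$.* Then each $K(n)$ is finite. Let $a=g_{ij}\neq0$ be an entry of some $g\in K_\infty$. Put $z=e_i-e_{i'}$ and $z'=e_j-e_{j'}$, with distinct new indices $i'$ and $j'$. The matrix
$$Y=zaz'^*=(1-(i\;i'))\,g\,(1-(j\;j'))$$
lies in the rational span of a finite group of unitary matrices. So $Y^*$ is its adjoint for an invariant Euclidean inner product, and $\mathrm{Tr}(Y^*Y)=4\,\mathrm{tr}(\bar aa)$ is positive. Here $\mathrm{tr}$ is the regular trace of $D$, which is integral on $R$. Since $\sum\mathrm{tr}(\bar v_iv_i)=\dim D$ for each vertex $v$, the system is bounded, a contradiction.

If all archimedean places were definite, the groups $U(S)$ would be finite and we would be in Case 1. So there is an indefinite place.

*Case 2: $\mathfrak g$ is non-zero and diagonal.* Let $a\neq0$ be a diagonal entry of an element of $\mathfrak g$. Subtracting a permuted copy gives $e_1ae_1^*-e_lae_l^*\in\mathfrak g$. Conjugating shows that $vav^*$ is diagonal for every vertex $v$. Its rank over $\mathbb Q$ is at most $\dim D$, so it has at most $\dim D$ non-zero rows. The same bound holds for the support of $va=(vav^*)v$.

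Consider the elements $c\in D$ for which the supports of all the vectors $vc$ have bounded size. They form a right ideal. By substitution they also form a left ideal. This ideal contains the non-zero skew element $a$, so it is $D$. Again $K$ is bounded, a contradiction.

*Case 3: $\mathfrak g$ is not diagonal.* The set $I=\{Y_{12}:Y\in\mathfrak g\}$ is a non-zero subspace stable under the involution. Let $Y_{12}=a$, and assume that the indices $3$ and $4$ are new. Applying $(1-\mathrm{Ad}(1\;3))(1-\mathrm{Ad}(2\;4))$ to $Y$ gives
$$zaz'^*-z'\bar az^*\in\mathfrak g,\qquad z=e_1-e_3,\quad z'=e_2-e_4.\tag{7.1}$$
Conjugating by elements of $K_\infty$ supported away from $2,3,4$ shows that $v_ia\in I$ for every entry $v_i$ of a vertex. So $I$ is an ideal, and $I=D$.

Let $V\subset\mathbb Q^m$ be the sum-zero subspace, and let $D^+$ and $D^-$ be the hermitian and skew elements. The unitary Lie algebra of $\mathbf 1^\perp=V\otimes D$ is
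$$\mathfrak u=(\Lambda^2V\otimes D^+)\oplus(S^2_0V\otimes D^-)\oplus(1\otimes D^-).$$
Since $\Lambda^2V$ is irreducible under $\Sigma_m$, (7.1) shows that $\mathfrak g$ contains the first summand, and in particular $\mathfrak{so}(V)$. Since the traceless part $S^2_0V$ is irreducible under $\mathfrak{so}(V)$, it also contains the second. The third summand normalises the first two, so these generate a non-central ideal of $\mathfrak u$. Hence $\mathfrak g$ contains the simple Lie algebra $[\mathfrak u,\mathfrak u]$ of $\mathbf H$.

By arithmeticity, a finite-index subgroup of $\Delta$ acts through some $K(n)$. By saturation it acts through $K(m)$. ∎

For the rest of §7 we assume that there is an indefinite place.

### 7.3. Approximation in general position

Let $\mathcal S(q)$ consist of the primes dividing $q$ and the definite places.

**Lemma 7.3.** *Let $n$ be large in terms of $s$ and $\dim D$, and let $q$ be even. Let $B\subset R^n$ have at most $s$ elements, and let $b$ be a tuple in $B$ that is unimodular over $R[1/q]$. For $c_i\in R$, consider the equations*
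$$\langle b_i,w\rangle=c_i,\qquad\langle w,w\rangle=1.\tag{7.2}$$
*Suppose that for each $\nu\in\mathcal S(q)$ they have a solution $w_\nu$, integral if $\nu$ is a prime, with $(b,w_\nu)$ unimodular over $D_\nu$. Then they have a solution $w\in R^n$ that is arbitrarily close to all the $w_\nu$ and is $R[1/q]$-independent of $B$.*

*Proof.* We impose independence by adding one linear equation. We repeatedly use the following observation. The vectors of $\mathbb Z^n$, or of $\mathbb Z_p^n$, orthogonal to $t$ given vectors form a direct summand of corank at most $t\dim D$. Modulo any prime, the dot product on this summand has rank at least $n-2t\dim D$.

Let $\Lambda=\mathbb Z^n\cap B^\perp$. For $p\mid q$, choose a primitive $y_p\in\Lambda\otimes\mathbb Z_p$ orthogonal to $w_p$, with $y_p\cdot y_p\neq0$. Choose a unit vector $y_\infty\in\Lambda\otimes\mathbb R$ orthogonal to $w_\nu$ for all definite $\nu$, and put $y_\nu=y_\infty$ at these places. Each tuple $(b,y_\nu,w_\nu)$ is unimodular. By the implicit function theorem, (7.2) together with $\langle y,w\rangle=\eta$ has a solution near $w_\nu$ whenever $(y,\eta)$ is near $(y_\nu,0)$.

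Fix a large integer $a$. By weak approximation in $\mathbb P(\Lambda\otimes\mathbb Q)$, there are infinitely many primitive $y\in\Lambda$ such that:

- the line of $y$ is close to that of $y_\nu$ for each $\nu\in\mathcal S(q)$;
- $y$ is not in the radical of $\Lambda/p$ for any $p\nmid q$.

The second condition concerns only the finitely many primes dividing the discriminant of $\Lambda$. Choose such a $y$ with $|y|$ much larger than $q^a$, and add the equation $\langle y,w\rangle=q^a$. After rescaling $y$, the previous paragraph shows that the enlarged system has solutions near all the $w_\nu$.

For $p\nmid q$, the tuple $(b,y)$ is unimodular over $R_p$, so the linear equations have a solution $w'\in R_p^n$. Since $p$ is odd, the observation provides isotropic $f,f'\in\mathbb Z_p^n$ with $f\cdot f'=1$, orthogonal to $b$, $y$ and $w'$. Then
$$w'+f+f'\cdot\tfrac12(1-\langle w',w'\rangle)$$
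solves all the equations, and forms a unimodular tuple with $(b,y)$ over $R_p$.

At an indefinite place, take instead $w'+f_0+\sum_{i\geq1} f_ia_i$. Here $w'$ solves the linear equations, the $f_i\in\mathbb R^n$ are orthonormal and orthogonal to $b,y,w'$, and $\sum\bar a_ia_i=-\langle w',w'\rangle$.

Theorem 7.1(c) now gives a solution $w\in R^n$ near the $w_\nu$. The vector $yq^{-a}$ is a dual of $w$ orthogonal to $B$. ∎

### 7.4. Congruence systems

Let $\mathcal W_q$ be the set of pairs $(w,j)$, where $w$ is a finitely supported vector over $R$ with
$$\langle w,w\rangle=1,\qquad\textstyle\sum_iw_i=1,\qquad w\equiv e_j\pmod q.$$

**Proposition 7.4.** *Let $4\mid q$. Suppose that all elements of $K_\infty$ are congruent to $1$ modulo $q$, and that all elements of $\mathcal W_q$ are vertices. Then $X_n$ is $k$-acyclic for all $n$ above a bound depending only on $k$ and $\dim D$.*

*Proof.* Take $r$ from Proposition 5.3. Call $\tau$ generic over $B$ if it is $R[1/q]$-independent of $B$ and, for all $w\in\tau$ and $b\in B\cup(\tau\smallsetminus w)$:

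- if $b$ is a vertex, its colour differs from that of $w$;
- $\|\langle b,w\rangle\|<\|b\|/2r$ at every definite place.

Vertices have norm $1$ and marks have norm $\sqrt n$, so (G1)–(G3) hold for $n>8r^2$.

For (G4), choose a colour $j$ not used in $B$. We apply Lemma 7.3 to the equations $w\perp x$, $\langle\mathbf 1,w\rangle=1$ and $\langle w,w\rangle=1$. We need local solutions that are congruent to $e_j$ modulo $q$ at the primes $p\mid q$, and that satisfy the inequalities at the definite places.

Let $p\mid q$. The vectors of $x\cup e_j$ reduce modulo $q$ to distinct basis vectors, so $(x,e_j,\mathbf 1)$ has a dual tuple over $R_p$. Put $y=e_j-\sum_{v\in x}y_v\langle v,e_j\rangle$. This solves the linear equations and is congruent to $e_j$. Also $\langle y,y\rangle=1+q^2h$ with $h$ hermitian. Rescaling the dual of $e_j$ by a unit gives $y'\perp x\cup\mathbf 1$ with $\langle y,y'\rangle=1$. For hermitian $a$, the vector $y+y'a$ has norm $1$ exactly when
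$$a=-\tfrac12\bigl(q^2h+a\langle y',y'\rangle a\bigr).$$
Since $4\mid q$, the right side is a contraction on the hermitian elements of $qR_p$. Its fixed point gives the local solution.

At a definite place, the Gram matrix of $(x,\mathbf 1/\sqrt n)$ is within $\frac12$ of the identity. So the linear equations have a solution $y$ in the span of $x\cup\mathbf 1$ with $\|y\|^2\leq2/n$. Choose a unit vector $f\in\mathbb R^n$ orthogonal to $B$, and put $w_\nu=y+f(1-\langle y,y\rangle)^{1/2}$. Then $\|\langle b,w_\nu\rangle\|\leq\|b\|\sqrt{2/n}<\|b\|/2r$ for all $b\in B$.

In both cases $(x,\mathbf 1,w_\nu)$ is unimodular. Lemma 7.3 yields $(w,j)\in\mathcal W_q$ satisfying (G4). ∎

### 7.5. Open orbits

An arithmetic system is not assumed to be defined by congruences. The next result nevertheless lets us apply Proposition 7.4.

**Proposition 7.5.** *Let $m$ be large in terms of $\dim D$, and let $\Gamma$ be a finite-index normal subgroup of $\Delta$. Then there is a $q$ such that $\Gamma e_1$ contains every $w\in R^m$ with $(w,1)\in\mathcal W_q$.*

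*Proof.* Write $W=\{w\in R^m:\langle w,w\rangle=\langle\mathbf 1,w\rangle=1\}$. We use the following principle.

(∗) Let $w$ and $w'$ be tuples, each forming a unimodular tuple over $D$ together with $\mathbf 1$. Suppose that $w'=\delta_pw$ with $\delta_p\in\Delta_p$ for all $p$. Then $w'=\delta w$ for some $\delta\in\Delta$, which may be taken close to $\delta_p$ at finitely many primes.

Indeed, Theorem 7.1(b) gives a rational element taking $w$ to $w'$, and Theorem 7.1(a) for $\mathbf G_{\mathbf 1,w}$ lets us correct it.

Put $v_0=e_1$. By strong approximation, $\Gamma$ is Zariski dense in $\mathbf H$ viewed over $\mathbb Q$. So we may choose $v_1,v_2\in\Gamma v_0$ with $(\mathbf 1,v_0,v_1,v_2)$ unimodular over $D$. Choose an even multiple $q_0$ of $m-1$ such that this tuple is unimodular over $R[1/q_0]$. By Theorem 7.1(b), we may also assume the following for all $p\nmid q_0$. The group $\Delta_p$ is transitive on the unimodular tuples over $R_p$ that begin with $\mathbf 1$ and have the Gram matrix of $(\mathbf 1,v_0)$, and likewise for $(\mathbf 1,v_0,v_1)$ and for $(\mathbf 1,v_1,v_2)$. Neighbourhoods will be taken at the places $\mathcal S(q_0)$.

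**Step 1.** *There is an open neighbourhood $\Omega$ of $v_2$ such that $\Gamma v_0$ contains every $w\in W\cap\Omega$ for which $(\mathbf 1,v_0,w)$ is unimodular over $R[1/q_0]$.*

Consider the following equations in $u$:
$$\langle\mathbf 1,u\rangle=\langle u,u\rangle=1,\qquad\langle v_0,u\rangle=\langle v_0,v_1\rangle,\qquad\langle w,u\rangle=\langle v_2,v_1\rangle.$$
For $w$ near $v_2$ they have local solutions near $v_1$, by the implicit function theorem. Lemma 7.3 gives a solution $u\in W$ near $v_1$, with $(\mathbf 1,v_0,w,u)$ unimodular over $R[1/q_0]$.

For every $p$, the pair $(v_0,u)$ lies in the $\Delta_p$-orbit of $(v_0,v_1)$, and $(u,w)$ lies in that of $(v_1,v_2)$. For $p\mid q_0$ this holds because the orbits are open among pairs with the same Gram data. For other $p$ it holds by the choice of $q_0$. By (∗), the same is true for $\Delta$-orbits. Since $\Gamma$ is normal, $\Delta$ preserves the relation of lying in a common $\Gamma$-orbit. Hence $\Gamma v_0=\Gamma u=\Gamma w$.

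**Step 2.** Let $q$ be a high power of $q_0$, and let $w'\in W$ be congruent to $v_0$ modulo $q$. The Gram matrix of $(\mathbf 1,w')$ has determinant $m-1$, so this pair is unimodular over $R[1/q_0]$. By (∗), we have $w'=\delta v_0$ for some $\delta\in\Delta$ close to $1$ at the primes dividing $q_0$.

The product of the groups $\mathbf H(F_\nu)$ over the definite places is compact and connected. By strong approximation, $\Delta$ is dense in it, and hence so is every finite-index subgroup. Multiplying $\delta$ on the left by an element of $\Gamma$, we can therefore make it close to $1$ at all of $\mathcal S(q_0)$. Then $\delta v_0\in\Gamma w'$ and $v_2\in\delta\Omega$.

Lemma 7.3 gives $w\in W\cap\Omega\cap\delta\Omega$ that is $R[1/q_0]$-independent of $\{\mathbf 1,v_0,\delta v_0\}$. Step 1 applies to both $w$ and $\delta^{-1}w$. Thus $\Gamma v_0=\Gamma w=\Gamma\delta v_0=\Gamma w'$. ∎

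**Corollary 7.6.** *Let $K$ be arithmetic, reduced and unbounded. Then for some $q\geq1$, the kernel $K_q$ of reduction modulo $q$ is tame.*

*Proof.* Let $E_q(S)\leq U(S)$ consist of the matrices congruent to $1$ modulo $q$ that fix $\sum_{i\in S}e_i$. This is a saturated system, and its vertex set is $\mathcal W_q$. Indeed, for $(w,j)\in\mathcal W_q$ and $l$ new, the matrix
$$\bigl(1-(w-e_l)(w-e_l)^*\bigr)\cdot(j\;l)\tag{7.3}$$
lies in $E_q$ and takes $e_j$ to $w$.

Apply Proposition 7.4 to $E_q$ with $k=0$. It gives an $m$, independent of $q\in4\mathbb Z_{>0}$, such that $E_q$ is generated by the groups $E_q(T)$ with $|T|=m$. Enlarge $m$ so that Lemma 7.2 and Proposition 7.5 apply. They give a $q$ divisible by $4$ such that $(ge_i,i)$ is a vertex of $K$ whenever $g\in E_q(T)$ and $|T|=m$.

Such a $g$ preserves the set of vertices of $K$. To see this, take a vertex $v$ and a new index $i'$ for each $i\in T$. The element
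$$\prod_{i\in T}t_{ge_i,e_{i'}}\cdot\prod_{i\in T}t_{e_i,e_{i'}}$$
lies in $K_\infty$ and agrees with $g$ on $v$. It follows that all of $E_q$ preserves the vertices of $K$. Hence every element of $\mathcal W_q$ is a vertex of $K$.

By Lemma 5.1(a), the matrices (7.3) then lie in $K_q$. So every element of $\mathcal W_q$ is a vertex of the saturated system $K_q$, and Proposition 7.4 applies to it. ∎

## 8. Proof of tameness for arithmetic systems

We first remove the assumption of saturation.

**Lemma 8.1.** *Let $K$ be an arithmetic system, and put $K'(S)=K_\infty\cap U(S)$. Then $K'$ is saturated and arithmetic. If $K'$ is tame, so is $K$.*

*Proof.* Saturation is clear. Up to a finite kernel, $K'(S)$ is an increasing union of the arithmetic groups $K(n)\cap U(S)$. The identity components of their Zariski closures eventually equal a fixed group $\mathbf J$. Their images in the quotient of the normaliser of $\mathbf J$ by $\mathbf J$ are finite subgroups of a fixed linear group over $\mathbb Q$. These have bounded order by Minkowski's theorem. So $K'(S)$ is arithmetic, and in particular finitely generated.

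If $K'$ is tame, its coset complexes are eventually connected. It is then generated by the groups $K'(S)$ with $|S|=m$, for some $m$. Finite generation gives $K'(m)\leq K(n)$ for large $n$, and symmetry gives $K'(n)=K(n)$. Tameness depends only on the values on large sets. ∎

*Proof of Theorem D.* We induct lexicographically on the rank of $R$ and the order of its torsion subgroup. This pair does not increase on passing to a subring, and it decreases on passing to a proper quotient. The zero ring is trivial. By Lemma 8.1 we may assume that $K$ is saturated. After passing to a subring, we may also assume that it is reduced.

For an ideal $I$ stable under the involution, let $K_I$ be the kernel of reduction modulo $I$. It is an arithmetic system. The quotient $K/K_I$ is an arithmetic system over $R/I$, because arithmeticity is preserved by surjections of $\mathbb Q$-groups [PR, Theorem 4.1].

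Suppose first that there are non-zero such ideals $I$ and $J$ with $IJ=0$. Then $K/K_I$ and $K_I/K_{I\cap J}$ are arithmetic systems over $R/I$ and $R/J$, so they are tame by induction. Since $(I\cap J)^2=0$, the map $g\mapsto g-1$ embeds $K_{I\cap J}$ in the finitely generated OI-module of matrices over $I\cap J$. Lemmas 2.3 and 2.5 show that $K$ is tame.

Now suppose that there are no such ideals. If $e$ is the exponent of the torsion ideal of $R$, then that ideal annihilates $eR$. So $R$ is finite or torsion-free. Moreover $R$, respectively $R\otimes\mathbb Q$, has zero radical and is $*$-simple.

If $R$ is finite, Proposition 6.1 applies. If $R$ is an order and $K$ is bounded, Corollary 5.4 applies. In the remaining case, Lemma 7.2 provides an indefinite place, and Corollary 7.6 provides a $q$ for which $K_q$ is tame. The quotient $K/K_q$ is a system over the finite ring $R/qR$, so it is tame by induction. Lemma 2.3 shows that $K$ is tame. ∎

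This completes the proofs of Theorems A, B and C.
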